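\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\m}{\mathfrak m}
\newcommand{\CC}{\mathbb C}
\newcommand{\Y}{\mathcal Y}
\newcommand{\Yt}{\mathcal Y^{\rm tw}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H^+}
\newcommand{\cK}{\mathcal K}
\newcommand{\sS}{\mathsf S}
\newcommand{\ot}{\otimes}
\newcommand{\id}{\mathrm{id}}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}

\title{Universal $K$-Matrix and Reflection Equation\\ Presentation of Twisted Yangians}
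\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a universal $K$-matrix for the twisted Yangian attached to any involution, possibly trivial, of any simple complex Lie algebra. We deduce that each twisted Yangian is presented by a reflection equation and a normalization, and that any non-trivial finite-dimensional irreducible module of the Yangian may serve as the auxiliary space. We classify the solutions of the reflection equation on such modules that are invertible at infinity. We show that the universal $K$-matrix is rational up to a scalar on irreducible modules, and has a meromorphic Borel sum on all finite-dimensional modules. The cases $\mathfrak{sl}_3$ and $E_8$ are given as examples.
\end{abstract}

\section{Introduction}

Drinfeld's paper \cite{Dri85} on the Yangian of a simple complex Lie algebra $\g$ begins with a quantization of $\g[t]$ by generators $x$, $J(x)$ and explicit relations. It goes on to show that this quantization has a universal $R$-matrix, that the $R$-matrix is rational up to a scalar on irreducible modules, and that the Yangian can be rebuilt from any one of the resulting $RTT$ relations. The last result was proved in detail by Wendlandt \cite{Wen}. The universal $R$-matrix diverges in general, and Gautam, Toledano Laredo and Wendlandt \cite{GTW} resummed it on finite-dimensional modules.

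For systems with a boundary the Yang--Baxter equation is supplemented by the reflection equation of Cherednik \cite{Che} and Sklyanin \cite{Skl}, and the Yangian is replaced by a coideal subalgebra, the twisted Yangian of an involution $\theta$ of $\g$. For classical $\g$ these algebras were defined from known solutions of the reflection equation in the vector representation \cite{Ols,MR,GR}. For general $\g$, generators were found by Delius, MacKay and Short \cite{DMS,Mac}, who used them to compute $K$-matrices in particular representations.

The boundary version of Drinfeld's first result is due to Belliard and Regelskis \cite[Theorems 5.5 and 5.6]{BR}, and to Belliard and Cramp\'e \cite{BC} in rank one. The theorems of \cite{BR} describe the homogeneous quantization of the twisted current algebra for $\operatorname{rank}\g\ge2$. They use one list of relations for $\theta\ne\id$ and another for $\theta=\id$, and the proof of the latter is given in outline. Lu \cite{Lu26} has recently proved the PBW theorem for all $(\g,\theta)$ and classified the quantizations inside the Yangian. Smaller presentations are available in split and quasi-split types \cite{Lu25,HL,Lu26}. Gombor \cite{Gom} showed that a $K$-matrix which is invertible at infinity determines an involution. On a module irreducible over $\g$, he also showed that it is unique up to a scalar and at most one parameter (see also \cite{BS}). Some $K$-matrices have been constructed geometrically \cite{Li}. To our knowledge there has been no general existence theorem for rational $K$-matrices, and no reflection equation presentation in exceptional types.

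The situation is better for $q$-deformations. Universal $K$-matrices exist for quantum symmetric pairs of finite \cite{BW,BK,Kolb} and Kac--Moody type \cite{AV1,AV2}, and they yield trigonometric $K$-matrices \cite{AV3}; see \cite{ALPV} for recent analytic results. These constructions rest on the Chevalley--Serre presentation and the quasi-$K$-matrix. We take the form of our axioms from these works, but the construction is different.

In this paper we prove boundary versions of all the remaining results listed in the first paragraph, for every simple $\g$ and every $\theta$ with $\theta^2=\id$. The main results are Theorems \ref{T:K}, \ref{T:tensor} and \ref{T:pres}. They strengthen the existence and presentation statements of \cite[Theorems 5.5 and 5.6]{BR}. The quantization constructed there carries a unique universal $K$-matrix, and its defining relations can be written in one closed form, with no restriction on the rank or on $\theta$. Theorems \ref{T:rat}, \ref{T:class} and \ref{T:mero} give the consequences for finite-dimensional modules.

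Like Drinfeld's, our construction is cohomological. We solve the fusion equation for the $K$-matrix order by order, without reference to the twisted Yangian. The obstructions lie in $\Lambda^2\g[t]$, and they vanish because the equation is invariant under an anti-automorphism of the Yangian. The twisted Yangian is then recovered from the solution. We do not use the defining relations of \cite{BR} or the results of \cite{Lu26}, and we do not reprove the uniqueness of the quantization.

Section \ref{S:2} fixes notation and recalls the universal $R$-matrix. Section \ref{S:3} states the main theorems, and Section \ref{S:4} treats finite-dimensional modules. Section \ref{S:5} contains the examples. The proofs are collected in Section \ref{S:6}.

\section{Definitions and preliminaries}\label{S:2}

\subsection{Lie algebra and symmetric pair}

Let $\g$ be a finite-dimensional simple complex Lie algebra. Fix a positive multiple $(\,,)$ of the Killing form and an orthonormal basis $\{x_a\}$. Put $\Omega=\sum_a x_a\ot x_a$ and $C_\g=\sum_a x_a^2$, and let $c_\g>0$ be the eigenvalue of $C_\g$ on $\g$.

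Let $\theta$ be an automorphism of $\g$ with $\theta^2=\id$, and let $\h$ and $\m$ be its eigenspaces for $+1$ and $-1$. We have the corresponding decompositions $\Omega=\Omega_\h+\Omega_\m$ and $C_\g=C_\h+C_\m$, and we put $\Omega^\theta=(\id\ot\theta)\Omega$. The twisted current algebra $\cH=\h[t^2]\oplus t\m[t^2]$ is the fixed-point subalgebra of the involution $\check\theta\colon xt^r\mapsto(-1)^r\theta(x)t^r$ of $\g[t]$. It is generated by $\h$ and $t\m$ if $\theta\neq\id$, and by $\g$ and $t^2\g$ if $\theta=\id$.

\subsection{Yangian and its involutions}

Let $\Y$ be the Yangian of $\g$ in the J presentation \cite{Dri85}, \cite[Theorem 5.4]{BR}, taken over $\CC[\hbar]$. It is a graded Hopf algebra generated by elements $x$ of degree $0$ and $J(x)$ of degree $1$, where $x\in\g$ and $\deg\hbar=1$. The elements $x$ are primitive, and
\[
\Delta J(x)=J(x)\ot1+1\ot J(x)+\tfrac12\hbar[x\ot1,\Omega],\qquad S(J(x))=-J(x)+\kappa x,\qquad \kappa=\tfrac14\hbar c_\g .
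\]
It is a free $\CC[\hbar]$-module and $\Y/\hbar\Y=U(\g[t])$ \cite{Lev}. A bar denotes reduction modulo $\hbar$, and tensor products of $\CC[\hbar]$-modules are over $\CC[\hbar]$. The shift $\tau_a\colon x\mapsto x$, $J(x)\mapsto J(x)+ax$ is a Hopf algebra automorphism, and $a$ may also be an indeterminate.

Drinfeld's relations are $\theta$-invariant, and each has a definite parity in $J$. Hence
\[
\psi(x)=\theta(x),\qquad \psi(J(x))=-J(\theta(x))
\]
defines an algebra automorphism of $\Y$. We also use the algebra anti-automorphisms
\[
\alpha=\tau_\kappa S\colon\ x\mapsto-x,\ \ J(x)\mapsto-J(x),\qquad\qquad \beta=\alpha\psi .
\]
One checks on generators that $\psi$, $\alpha$, $\beta$ are commuting involutions, and that
\[
\Delta\psi=(\psi\ot\psi)\Delta^\op,\qquad \Delta\alpha=(\alpha\ot\alpha)\Delta^\op,\qquad \psi\tau_a=\tau_{-a}\psi,\qquad \alpha\tau_a=\tau_a\alpha .
\]
Modulo $\hbar$, the maps $\psi$, $\alpha$, $\beta$ act on $\g[t]$ as $\check\theta$, $-1$, $-\check\theta$. We write $\Delta_z=(\tau_z\ot\id)\Delta$ and $\Delta_z^\op=(\tau_z\ot\id)\Delta^\op$.

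\subsection{Universal $R$-matrix}

We use Drinfeld's theorem \cite[Theorem 3]{Dri85} in the conventions of \cite[Theorem 1.1 and Section~7]{GTW}. There is a unique series $R(z)=1+\sum_{n\ge1}R^{(n)}z^{-n}$ with coefficients in $\Y\ot\Y$ such that, for all $a\in\Y$,
\begin{equation}\label{R1}
R(z)\Delta_z(a)=\Delta_z^\op(a)R(z),\qquad(\Delta\ot\id)R=R_{13}R_{23},\qquad(\id\ot\Delta)R=R_{13}R_{12}.
\end{equation}
It satisfies $R(z)^{-1}=R_{21}(-z)$ and $(\tau_a\ot\tau_b)R(z)=R(z+a-b)$. The coefficient $R^{(n)}$ is homogeneous of degree $n$ and divisible by $\hbar$. Writing $\g[t]\ot\g[t]=(\g\ot\g)[s,t]$, we have
\begin{equation}\label{R2}
\overline{\hbar^{-1}(R(z)-1)}=\frac{\Omega}{z+s-t}.
\end{equation}
In particular $R^{(1)}=\hbar\Omega$, and
\begin{equation}\label{R3}
R^{(2)}\in\hbar\sum_a\big(x_a\ot J(x_a)-J(x_a)\ot x_a\big)+\hbar^2U(\g)\ot U(\g).
\end{equation}

The last two equations in \eqref{R1} give $(S\ot S)R=R$, so $(\alpha\ot\alpha)R=R$. The series $(\psi\ot\psi)R(-z)^{-1}$ also satisfies \eqref{R1}, so $(\psi\ot\psi)R=R_{21}$ by uniqueness. It follows that
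\[
Q(z):=(\id\ot\psi)R(z)
\]
has the following properties:
\begin{gather}
(\Delta\ot\id)Q=Q_{13}Q_{23},\qquad(\id\ot\Delta)Q=Q_{12}Q_{13},\qquad Q_{21}=Q=(\alpha\ot\alpha)Q,\label{Q1}\\
(\tau_a\ot\tau_b)Q(z)=Q(z+a+b),\qquad(\psi\ot\id)R(-z)=Q(z)^{-1}.\label{Q2}
\end{gather}

Identities in two variables with coefficients in an algebra $A$ are read in the ring $\prod_{n\ge0}A\ot\CC(u,v)_{-n}$, where $\CC(u,v)_{-n}$ is the space of homogeneous rational functions of degree $-n$. This ring contains all power series in $u^{-1}$, $v^{-1}$ and $(u\pm v)^{-1}$. An identity holds in it if and only if it holds after expansion in the region $|v|\gg|u|$. We may set $v=u$ when there is no pole there.

\subsection{Twisted Yangian}

\begin{Definition}[\cite{DMS,Mac,BR}]
The twisted Yangian $\Yt$ is the $\CC[\hbar]$-subalgebra of $\Y$ generated by $\h$ and the elements
\begin{align*}
B(y)&=J(y)+\tfrac14\hbar[y,C_\h],\quad y\in\m, &&\text{if }\theta\ne\id,\\
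G(x)&=c_\g^{-1}\sum_a\big[J([x,x_a]),J(x_a)\big]+\tfrac14\hbar[J(x),C_\g],\quad x\in\g, &&\text{if }\theta=\id.
\end{align*}
\end{Definition}

These elements lift $yt$ and $xt^2$, and $\beta$ changes their signs. Put $da=\Delta(a)-a\ot1-1\ot a$. The direct computations of \cite[Sections 7.3 and 7.4]{BR}, which are valid in any rank, give
\begin{equation}\label{dB}
dB(y)=\hbar[y\ot1,\Omega_\h],\qquad dG(x)\in\hbar[J(x)\ot1,\Omega]+\hbar^2U(\g)\ot U(\g).
\end{equation}

We write $Y$ and $Y^{\rm tw}$ for the specializations at $\hbar=1$, with the filtrations inherited from the grading. All modules are finite-dimensional modules over $Y$ or $Y^{\rm tw}$. For a $Y$-module $(V,\rho)$, the module $V(a)$ is $(V,\rho\tau_a)$. If $V$ is irreducible and non-trivial, then $\rho$ is injective on $\g$.

\section{Twisted Yangians and the universal $K$-matrix}\label{S:3}

\subsection{Universal $K$-matrix}

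\begin{Theorem}\label{T:K}
There is a unique series $K(z)\in1+z^{-1}\Y[[z^{-1}]]$ such that
\begin{gather}
K(z)\,\tau_z(b)=\tau_z\psi(b)\,K(z)\qquad\text{for all }b\in\Yt,\label{K1}\\
\Delta K(z)=K_1(z)\,Q(2z)\,K_2(z).\label{K2}
\end{gather}
It satisfies $K(z)=1+\frac14\hbar(C_\h-C_\m)z^{-1}+O(z^{-2})$ and
\begin{equation}\label{K3}
\alpha K(z)=K(z),\qquad\tau_aK(z)=K(z+a),\qquad\psi K(-z)=K(z)^{-1}.
\end{equation}
\end{Theorem}

Following Sklyanin \cite{Skl}, we dress $K$ with two $R$-matrices:
\[
\cK(z):=Q(z)\,K_1(z)\,R(z).
\]
Note that $(\id\ot\varepsilon)\cK=K$. The \emph{right coefficients} of a series over $\Y\ot\Y$ are the elements obtained by expanding the first tensor factor of its coefficients in a homogeneous $\CC[\hbar]$-basis of $\Y$.

\begin{Theorem}\label{T:tensor}
The right coefficients of $\hbar^{-1}(\cK(z)-1)$ generate $\Yt$. This algebra is a $\beta$-stable left coideal, free over $\CC[\hbar]$, and its inclusion in $\Y$ identifies $\Yt/\hbar\Yt$ with $U(\cH)$. For $b\in\Yt$ we have
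\begin{gather}
\cK(z)\,(\tau_z\ot\id)\Delta(b)=(\tau_z\psi\ot\id)\Delta(b)\,\cK(z),\qquad(\tau_a\ot\id)\cK(z)=\cK(z+a),\label{cK1}\\
(\Delta\ot\id)\cK(z)=\cK_{13}(z)Q_{12}(2z)\cK_{23}(z),\qquad(\id\ot\Delta)\cK(z)=Q_{12}(z)\cK_{13}(z)R_{12}(z),\label{cK2}\\
R_{12}(u-v)\cK_{13}(u)Q_{12}(u+v)\cK_{23}(v)=\cK_{23}(v)Q_{12}(u+v)\cK_{13}(u)R_{12}(u-v).\label{cK3}
\end{gather}
Moreover, writing $Q(2z)=\sum q'\ot q''$,
\begin{equation}\label{cross}
\Big(\sum(S(q')\ot1)\cdot(\id\ot\beta)\cK(z-\kappa)\cdot(q''\ot1)\Big)\,\cK(z)=1 .
\end{equation}
\end{Theorem}

\begin{Remark}
The statement on $\Yt/\hbar\Yt$ is the PBW theorem of \cite[Remark 5.8]{BR} and \cite{Lu26}; we obtain a new proof of it. Equations \eqref{K2} and \eqref{cross} are universal forms of boundary fusion \cite{MN} and boundary crossing \cite{GZ}. Applying $\id\ot\varepsilon$ to \eqref{cross} expresses twice the $n$-th coefficient of $K$ through the earlier ones and $Q$. This gives an explicit recursion for $K$.
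\end{Remark}

\subsection{Reflection equation presentation}

Let $(V,\rho)$ be a non-trivial irreducible $Y$-module, and put $\cK_V=(\rho\ot\id)\cK$. In this subsection $R$ and $Q$ are evaluated on $V\ot V$.

\begin{Definition}
The extended twisted Yangian $X(V,\theta)$ is the algebra generated by the matrix entries of the coefficients of $\sS(u)=1+\sum_{r\ge1}\sS^{(r)}u^{-r}$, where $\sS^{(r)}\in\End V\ot X(V,\theta)$, subject to
\begin{equation}\label{RE}
R(u-v)\,\sS_1(u)\,Q(u+v)\,\sS_2(v)=\sS_2(v)\,Q(u+v)\,\sS_1(u)\,R(u-v).
\end{equation}
It is filtered by $\deg\sS^{(r)}=r-1$.
\end{Definition}

Scalar factors of $R$ and $Q$ cancel in \eqref{RE}. By \cite[Theorem 4]{Dri85} both may therefore be replaced there by rational matrices.

\begin{Theorem}\label{T:pres}
Let $f(u)=1+\sum_{r\ge1}f_ru^{-r}$, where the $f_r$ are indeterminates of degree $r-1$. The assignment $\sS(u)\mapsto f(u)\cK_V(u)$ defines an isomorphism of filtered algebras
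\[
\Phi\colon X(V,\theta)\longrightarrow Y^{\rm tw}\ot\CC[f_1,f_2,\dots].
\]
Consequently:
\begin{enumerate}
\item[(i)] $Y^{\rm tw}$ is the subalgebra of $X(V,\theta)$ fixed by all automorphisms $\sS(u)\mapsto g(u)\sS(u)$, where $g\in1+u^{-1}\CC[[u^{-1}]]$.
\item[(ii)] If $V(a)\ot V$ contains a non-zero $Y$-invariant vector $\xi$ for some $a\in\CC$, then $Y^{\rm tw}$ has the defining relations \eqref{RE} and
\begin{equation}\label{norm}
\sS_1(u+a)\,Q(2u+a)\,\sS_2(u)\,\xi=\xi .
\end{equation}
\end{enumerate}
\end{Theorem}

\begin{Remark}
Modules as in (ii) exist for every $\g$. Passing to the dual module permutes the Drinfeld polynomials by $-w_0$ and shifts them by a common constant \cite{CP}. So it is enough that the Drinfeld polynomials of $V$ be invariant under $-w_0$. The graded algebra $\Yt$ is recovered from $Y^{\rm tw}$ as its Rees algebra. Thus \eqref{RE} and \eqref{norm} present the quantization of \cite{BR} in all cases. We make no statement about the explicit coefficient tensors in the relations of \cite{BR}.
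\end{Remark}

\section{$K$-matrices on finite-dimensional modules}\label{S:4}

\subsection{Rational $K$-matrices}

For a $Y$-module $V$ and a $Y^{\rm tw}$-module $M$, let $\cK_{V,M}(z)$ be the action of $\cK(z)$ on $V\ot M$.

\begin{Theorem}\label{T:rat}
If $V$ and $M$ are irreducible, then $\cK_{V,M}(z)$ is the product of a scalar series and a rational matrix. Up to a scalar it is the only solution of the first equation in \eqref{cK1} on $V\ot M$.
\end{Theorem}

Every solution that is invertible at infinity arises in this way, up to a scalar factor and a shift. A general reflection matrix maps a module $(V,\rho)$ to a second module. If its value at infinity is invertible, we use that value to identify the two underlying spaces. So let $\rho'$ be a second representation of $Y$ on $V$. Write $R^{\rho\rho'}=(\rho\ot\rho')R$, and let $R^{\rho\rho'}_{21}$ be its conjugate by the flip.

\begin{Theorem}\label{T:class}
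Let $(V,\rho)$ be irreducible and non-trivial. The equation
\begin{equation}\label{genRE}
R^{\rho'\rho'}_{21}(u-v)\,k_1(u)\,R^{\rho\rho'}(u+v)\,k_2(v)=k_2(v)\,R^{\rho\rho'}_{21}(u+v)\,k_1(u)\,R^{\rho\rho}(u-v)
\end{equation}
has a solution $k(z)\in1+z^{-1}\End V[[z^{-1}]]$ if and only if $\rho'=\rho\tau_a\psi$, where $a\in\CC$ and $\psi$ is attached to some $\theta$ with $\theta^2=\id$. In that case the solutions are exactly the series
\[
k(z)=g(z)\,\cK_{V,\chi}(z+a/2),
\]
where $g\in1+z^{-1}\CC[[z^{-1}]]$ and $\chi$ is a character of $Y^{\rm tw}$. Restriction to $\h$ identifies the set of these characters with $(\h/[\h,\h])^*$.
\end{Theorem}

\begin{Remark}
The appearance of $\theta$, and the uniqueness when $V$ is irreducible over $\g$, are due to Gombor \cite{Gom}. The existence, and the uniqueness for all irreducible $Y$-modules, are the new parts. There are also solutions whose value at infinity is singular \cite{Gom}; we do not classify those.
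\end{Remark}

\subsection{Meromorphic $K$-matrices}

Let $\varphi=c+\sum_{n\ge0}\varphi_nz^{-n-1}$ have coefficients in a finite-dimensional space. Its Borel transform is $\hat\varphi(\zeta)=\sum_n\varphi_n\zeta^n/n!$. We call $\varphi$ \emph{summable} if $\hat\varphi$ converges near $0$ and extends holomorphically to some half-strip $D=\{\zeta:\operatorname{dist}(\zeta,[0,\infty))<\delta\}$, with $|\hat\varphi(\zeta)|\le Ce^{C|\zeta|}$. The Borel sum
\[
\varphi^\uparrow(z)=c+\int_0^\infty\hat\varphi(\zeta)e^{-z\zeta}\,d\zeta
\]
is then holomorphic in a right half-plane and asymptotic to $\varphi$. Convergent series are summable. Summability is preserved by products, exponentials and the substitutions $z\mapsto z+a$, $z\mapsto2z$. Borel summation commutes with these operations and with multiplication by polynomials in $z$. See \cite{Sau}, where such series are called fine-summable.

\begin{Theorem}\label{T:mero}
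For every $Y$-module $V$ and every $Y^{\rm tw}$-module $M$, the series $\cK_{V,M}(z)$ is summable, and $\cK^\uparrow_{V,M}(z)$ extends to a meromorphic function on $\CC$. These functions are natural in $V$ and $M$. They satisfy \eqref{cK1}--\eqref{cK3}, with $R$ and $Q$ replaced by their Borel sums.
\end{Theorem}

\section{Examples}\label{S:5}

\subsection{Twisted Yangians of $\mathfrak{sl}_3$}

Take the trace form and $V=\CC^3$ with $J=0$. Then $R(z)$ is proportional to $1+P/z$, where $P$ is the flip. For the three involutions considered in \cite[Section 6]{BR}, the matrix $Q(z)$ is proportional to
\[
1+\frac Pz\quad(\h=\mathfrak{sl}_3),\qquad 1+\frac{E_2PE_2}{z}\quad(\h=\mathfrak{gl}_2),\qquad 1-\frac{P^{t_1}}{z+3/2}\quad(\h=\mathfrak{so}_3),
\]
where $E=\operatorname{diag}(1,1,-1)$. After an affine change of the spectral parameter, \eqref{RE} becomes the reflection equation of \cite{MR} for $\sS$ or $E\sS$ in the first two cases, and that of \cite{Ols} in the third.

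\subsection{Twisted Yangians of $E_8$}

Let the roots have square length $2$, so that $c_\g=60$. The space $V=\g\oplus\CC$ is an irreducible $Y$-module with $J(x)(y,\lambda)=(\lambda x,\nu(x,y))$ for a certain constant $\nu$ \cite[Theorem 8]{Dri85}. Since $-w_0=1$, Theorem \ref{T:pres}(ii) presents all three twisted Yangians of type $E_8$ by $249\times249$ matrices.

In each case $V$ is multiplicity free over $\h$, so $\rho K(z)$ is a combination of the projections $\pi$ onto the summands. For $\theta\ne\id$, the element $C_\h$ acts by $30$ on $\m$, and by $28$, $36$, $4$ on $\mathfrak{so}_{16}$, $\mathfrak e_7$, $\mathfrak{sl}_2$. We apply \eqref{K1} with $b=B(y)$ to the summands $\CC$ and $\m$. For $\theta=\id$ we apply it with $b=G(x)$ to the summand $\CC$. Up to a scalar series, $\rho K(z)$ equals
\begin{align*}
&\pi_\CC+\frac{2z+15}{2z-15}\,\pi_\g &&\text{for }\h=\g,\\
&\pi_\CC+\pi_\m+\frac{2z-1}{2z+1}\,\pi_{\mathfrak{so}_{16}} &&\text{for }\h=\mathfrak{so}_{16},\\
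&\pi_\CC+\pi_\m+\frac{2z+3}{2z-3}\,\pi_{\mathfrak e_7}+\frac{2z-13}{2z+13}\,\pi_{\mathfrak{sl}_2} &&\text{for }\h=\mathfrak e_7\oplus\mathfrak{sl}_2 .
\end{align*}
This way of computing intertwiners is that of \cite{DMS,Mac}. Theorem \ref{T:class} shows that each of these matrices solves the corresponding reflection equation, and is its only solution equal to $1$ at infinity, up to a scalar.

\section{Proofs}\label{S:6}

We construct $K$ in Section \ref{S:61}. We prove Theorem \ref{T:tensor} and equation \eqref{K1} in Sections \ref{S:62} and \ref{S:63}, and the uniqueness in Theorem \ref{T:K} in Section \ref{S:64}.

\subsection{A solution of the fusion equation}\label{S:61}

Call $e\in\Y\ot\Y$ a \emph{cocycle} if $(\Delta\ot\id)e+e\ot1=(\id\ot\Delta)e+1\ot e$. Every $da$ is a cocycle. Put $\iota(e)=((\alpha\ot\alpha)e)_{21}$, so that $\iota(da)=d\alpha(a)$.

\begin{Lemma}\label{L:coh}
{\rm(i)} A primitive element of $\Y$ that is $\alpha$-invariant or central is zero.

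{\rm(ii)} Every $\iota$-invariant cocycle $e$ of degree $n$ equals $da$ for an $\alpha$-invariant $a$ of degree $n$. If $\hbar$ divides $e$, then it divides $a$.
\end{Lemma}

\begin{proof}
(i) Divide a non-zero primitive element by the largest possible power of $\hbar$ and reduce it. The result is a non-zero element of $\g[t]$. But $\alpha=-1$ on $\g[t]$, and this Lie algebra has no centre.

(ii) In an enveloping algebra every cocycle is a coboundary plus a skew tensor in the Lie algebra \cite[Proposition 2.2]{Dri90}. So $\bar e=da'+w$, with $a'\in U(\g[t])$ of degree $n$ and $w\in\Lambda^2\g[t]$. Since $\iota(w)=-w$, averaging over $\iota$ gives $\bar e=d\big(\frac12(a'+\alpha a')\big)$. Lift $\frac12(a'+\alpha a')$ to an $\alpha$-invariant $a_0\in\Y$ of degree $n$. Then $e-da_0=\hbar e'$, where $e'$ is an $\iota$-invariant cocycle of degree $n-1$. Induction on $n$ gives $a$. If $\bar e=0$, then $\bar a$ is primitive and $\alpha$-invariant, so $\bar a=0$.
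\end{proof}

\begin{Proposition}\label{P:K}
Equation \eqref{K2} has a unique $\alpha$-invariant solution $K(z)=1+\sum_{n\ge1}K^{(n)}z^{-n}$. The coefficient $K^{(n)}$ has degree $n$ and is divisible by $\hbar$. Moreover, $K^{(1)}=\frac14\hbar(C_\h-C_\m)$ and \eqref{K3} holds.
\end{Proposition}

\begin{proof}
If two $\alpha$-invariant solutions differ, their first non-zero difference is primitive and $\alpha$-invariant. This contradicts Lemma \ref{L:coh}(i).

For existence write $Q=Q(2z)$. Suppose that $L=1+\sum_{i<n}K^{(i)}z^{-i}$ has $\alpha$-invariant coefficients of the stated form, and that
\begin{equation}\label{err}
L_1QL_2-\Delta L=e\,z^{-n}+O(z^{-n-1}).
\end{equation}
Then $e$ has degree $n$ and is divisible by $\hbar$. By \eqref{Q1}, the left side of \eqref{err} is $\iota$-invariant, and hence so is $e$. Using \eqref{err} twice and \eqref{Q1}, we find modulo $z^{-n-1}$
\begin{align*}
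(\Delta\ot\id)\Delta L&\equiv L_1Q_{12}L_2\,Q_{13}Q_{23}\,L_3-\big((\Delta\ot\id)e+e\ot1\big)z^{-n},\\
(\id\ot\Delta)\Delta L&\equiv L_1\,Q_{12}Q_{13}\,L_2Q_{23}L_3-\big((\id\ot\Delta)e+1\ot e\big)z^{-n}.
\end{align*}
The two products agree because $L_2$ commutes with $Q_{13}$. So $e$ is a cocycle. Choose $K^{(n)}$ with $dK^{(n)}=e$ by Lemma \ref{L:coh}(ii). Then $L+K^{(n)}z^{-n}$ solves \eqref{K2} modulo $z^{-n-1}$, which completes the induction. For $n=1$ we have $e=\frac12\hbar\Omega^\theta=d\big(\frac14\hbar(C_\h-C_\m)\big)$.

Finally, by \eqref{Q2}, the series $\tau_aK(z-a)$ and $(\psi K(-z))^{-1}$ are also $\alpha$-invariant solutions of \eqref{K2}. Uniqueness gives \eqref{K3}.
\end{proof}

From now on $K$ is this series.

\subsection{A proof of relations \eqref{cK2}--\eqref{cross}}\label{S:62}

The shift property in \eqref{cK1} follows from those of $Q$, $K$ and $R$. The second identity in \eqref{cK2} follows from \eqref{R1} and \eqref{Q1}.

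Apply the first equation of \eqref{R1}, with parameter $w$, to the first tensor factor of $Q(z)$. After relabelling the factors we get
\[
R_{13}(w)Q_{12}(z+w)Q_{23}(z)=Q_{23}(z)Q_{12}(z+w)R_{13}(w).
\]
There is no pole at $w=z$, so we may set $w=z$. Omitting arguments equal to $z$, we obtain
\[
(\Delta\ot\id)\cK=Q_{13}K_1\cdot Q_{23}Q_{12}(2z)R_{13}\cdot K_2R_{23}=Q_{13}K_1R_{13}\cdot Q_{12}(2z)\cdot Q_{23}K_2R_{23}.
\]
This is the first identity in \eqref{cK2}.

Next apply the first equation of \eqref{R1}, with parameter $w$, to the first factor of $\cK(z)$. By the identity just proved, the shift properties and $Q_{21}=Q$, the result is \eqref{cK3} with $u=z+w$ and $v=z$. Applying $\varepsilon$ to the third factor gives
\begin{equation}\label{KRE}
R(u-v)K_1(u)Q(u+v)K_2(v)=K_2(v)Q(u+v)K_1(u)R(u-v).
\end{equation}

We have $(\id\ot\psi)\cK=RK_1Q$. The anti-automorphism $\alpha\ot\alpha$ fixes each of the three factors. Hence
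\begin{equation}\label{ab}
(\alpha\ot\beta)\cK=\cK .
\end{equation}
Since $S=\tau_{-\kappa}\alpha$, this gives $(S\ot\id)\cK(z)=(\id\ot\beta)\cK(z-\kappa)$. Now apply $S$ to the first factor of the first identity in \eqref{cK2}, and multiply the first two factors. Equation \eqref{K2} gives $\varepsilon(K)=1$, so $(\varepsilon\ot\id)\cK=1$. The result is \eqref{cross}.

\subsection{A proof of Theorem \ref{T:tensor}}\label{S:63}

Let $\cA\subset\Y$ be the graded $\CC[\hbar]$-subalgebra generated by the right coefficients of $\hbar^{-1}(\cK-1)$. The second identity in \eqref{cK2} gives $\Delta(\cA)\subset\Y\ot\cA$, and \eqref{ab} gives $\beta(\cA)=\cA$. By \eqref{R2},
\begin{equation}\label{cl}
\overline{\hbar^{-1}\big(\cK(z)-K_1(z)\big)}=\frac{\Omega}{z+s-t}+\frac{\Omega^\theta}{z+s+t}=\sum_{r\ge0}\sum_a\frac{x_a\ot\big(x_a+(-1)^r\theta x_a\big)t^r}{(z+s)^{r+1}} .
\end{equation}
The right coefficients of $K_1$ are scalars. So the image of $\cA$ in $U(\g[t])$ is $U(\cH)$.

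{\it The intertwining property.} Multiply \eqref{KRE} on both sides by $R(u-v)^{-1}=R_{21}(v-u)$:
\[
K_1(u)\cdot Q(v+u)K_2(v)R_{21}(v-u)=R_{21}(v-u)K_2(v)Q(v+u)\cdot K_1(u).
\]
Expanded in $v^{-1}$, the two triple products are $(\tau_u\ot\id)\cK_{21}(v)$ and $(\tau_u\psi\ot\id)\cK_{21}(v)$. So \eqref{K1} holds for the generators of $\cA$, and hence on $\cA$. Since $\Delta^\op(\cA)\subset\cA\ot\Y$, the algebra $\cA$ lies in the graded subalgebra
\[
\cE=\big\{a\in\Y:\ K_1(z)\,(\tau_z\ot\id)\Delta^\op(a)=(\tau_z\psi\ot\id)\Delta^\op(a)\,K_1(z)\big\}.
\]
Applying $\psi\ot\id$ to \eqref{R1} at $-z$ gives
\[
Q(z)\,(\tau_z\psi\ot\id)\Delta^\op(a)=(\tau_z\psi\ot\id)\Delta(a)\,Q(z).
\]
Moving $R$, $K_1$ and $Q$ in turn past the coproduct now proves the first equation of \eqref{cK1} for $b\in\cA$.

{\it Flatness.} Symmetrization identifies $U(\g[t])$, as a coalgebra, with the polynomial functions on $\g[t]^*$, where $\Delta p(\xi,\eta)=p(\xi+\eta)$. It commutes with $\check\theta$. The subalgebra $U(\cH)$ corresponds to the functions that depend only on the restriction of their argument to $\cH$.

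Let $a\in\cE$. Reduce the defining equation modulo $\hbar$ and set $z=0$. This gives $\bar a(\xi+\eta)=\bar a(\check\theta^*\xi+\eta)$. So $\bar a$ is invariant under translation by the $(-1)$-eigenspace of $\check\theta^*$, which means that $\bar a\in U(\cH)$.

If $a$ is homogeneous, there is therefore $b\in\cA$ of the same degree with $a-b=\hbar a'$. Clearly $a'\in\cE$. Induction on the degree gives $\cE=\cA$. Since $\hbar a\in\cE$ implies $a\in\cE$, we conclude that
\begin{equation}\label{sat}
\cA\cap\hbar\Y=\hbar\cA,\qquad\cA/\hbar\cA=U(\cH).
\end{equation}
Being non-negatively graded and torsion free, $\cA$ is free over $\CC[\hbar]$. Its component of degree zero is $U(\h)$.

{\it Identification with $\Yt$.} The first step in the proof of the next lemma is the relative primitive element argument of \cite[Lemma 2.1]{Lu26}.

\begin{Lemma}
If $a\in\Y$ is homogeneous, $\beta(a)=-a$ and $da\in\Y\ot\cA$, then $a\in\cA$.
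\end{Lemma}

\begin{proof}
The tensor $d\bar a$ is symmetric and lies in $U(\g[t])\ot U(\cH)$, so it lies in $U(\cH)\ot U(\cH)$. If $p$ is the part of $\bar a$ of polynomial degree $j$, then $dp(\xi,\xi)=(2^j-2)p(\xi)$. So $p\in U(\cH)$ for $j\ne1$. Hence $\bar a\in U(\cH)+y$, where $y\in\g[t]$ and $\check\theta y=-y$. The map $\beta$ preserves $U(\cH)$ and fixes $y$, so $y=0$.

Lift $\bar a$ to a homogeneous $b\in\cA$ with $\beta(b)=-b$, and write $a-b=\hbar a'$. Then $\beta(a')=-a'$ and $\hbar\,da'\in\Y\ot\cA$. By \eqref{sat} and the freeness of $\Y$, we get $da'\in\Y\ot\cA$. Now use induction on the degree.
\end{proof}

By \eqref{dB}, the lemma applies to $B(y)$ and to $G(x)$. Hence $\Yt\subset\cA$. The image of $\Yt$ modulo $\hbar$ contains generators of $\cH$, so $\cA=\Yt+\hbar\cA$ by \eqref{sat}. Induction on the degree gives $\cA=\Yt$. This proves Theorem \ref{T:tensor} and \eqref{K1}. \qed

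\subsection{A proof of the uniqueness of $K$ and of Theorem \ref{T:rat}}\label{S:64}

\begin{Lemma}\label{L:dense}
For every $a\in\Y\ot\Yt$, the $\CC[z^{\pm1}]$-span of $\Delta_z(\Yt)$ contains an element of the form $a+O(z^{-1})$.
\end{Lemma}

\begin{proof}
We may assume that $a$ is homogeneous, of degree $n$. We claim that $(\tau_1\ot\id)\Delta$ maps $\Yt$ onto the quotient of $\Y\ot\Yt$ by the elements of degree greater than $n$. As $\hbar$ is nilpotent in this quotient, it suffices to check this modulo $\hbar$. There it follows from the surjectivity of
\[
\cH\longrightarrow\g[t]/t^{n+1}\g[t]\ \oplus\ \cH/(\cH\cap t^{n+1}\g[t]),\qquad x(t)\mapsto\big(x(1+t),x(t)\big).
\]
To reach $(p,q)$, choose $x\in\g[t]$ whose $n$-jets at $1$, $-1$, $0$ are $2p$, $0$, $q$, and take $\frac12(x+\check\theta x)$.

Now let $b=\sum_jb_j$, with $b_j$ of degree $j$, be a preimage of $a$. The map $\Delta_z$ preserves degrees when $\deg z=1$. Hence $\sum_jz^{n-j}\Delta_z(b_j)=a+O(z^{-1})$.
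\end{proof}

Suppose that $K'\neq K$ also satisfies \eqref{K1} and \eqref{K2}, and let $a$ be the first non-zero coefficient of $K'-K$. It is primitive by \eqref{K2}. It is also the leading coefficient of $K^{-1}K'-1$, which commutes with $\tau_z(\Yt)$. Applying $\id\ot\varepsilon$ to Lemma \ref{L:dense}, we see that $a$ is central in $\Y$. This contradicts Lemma \ref{L:coh}(i), and Theorem \ref{T:K} is proved.

Let $V$ and $M$ be irreducible, so that $Y\ot Y^{\rm tw}$ maps onto $\End(V\ot M)$. Suppose that a Laurent series in $z^{-1}$ over $\End(V\ot M)$ commutes with $\Delta_z(Y^{\rm tw})$. By Lemma \ref{L:dense} its leading coefficient is scalar. Subtracting the leading term and repeating, we find that the whole series is scalar.

So the solutions over $\CC((z^{-1}))$ of the first equation in \eqref{cK1} are the multiples of $\cK_{V,M}$. That equation is a linear system with coefficients in $\CC[z]$. Its solution space is therefore spanned by a rational solution. This proves Theorem \ref{T:rat}. \qed

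\subsection{A proof of Theorem \ref{T:pres}}\label{S:65}

We bound the associated graded algebra, as is done for the $RTT$ algebra in \cite{Wen}. We suppress $\rho$ where no confusion is possible.

\begin{Lemma}\label{L:lin}
{\rm(i)} If $\phi\colon\g\to\End V$ is $\g$-equivariant and $\sum_ax_a\ot\phi(x_a)=\sum_a\phi(x_a)\ot x_a$, then $\phi$ is a multiple of $\rho|_\g$.

{\rm(ii)} If $A\in\End V$ and $A_1+A_2$ commutes with $\Omega$ and with $R^{(2)}$, then $A\in\rho(\g)\oplus\CC$.
\end{Lemma}

\begin{proof}
(i) The $\rho(x_a)$ are linearly independent, so $\phi(\g)\subset\rho(\g)$. Now apply Schur's lemma.

(ii) We have $\sum_a[x_a,A]\ot x_a=-\sum_ax_a\ot[x_a,A]$, so $[\rho(\g),A]\subset\rho(\g)$. All derivations of $\g$ are inner, so $A=\rho(y)+Z$, where $y\in\g$ and $Z$ commutes with $\g$. As $R^{(2)}$ is $\g$-invariant, it commutes with $Z_1+Z_2$. By \eqref{R3}, the map $\phi(x)=[J(x),Z]$ then satisfies the hypothesis of (i). Also $\tr_V(\phi(x)x')=\tr_V(J(x)[Z,x'])=0$ for $x'\in\g$. Hence $\phi=0$. So $Z$ commutes with $Y$ and is scalar.
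\end{proof}

The map $\Phi$ is a homomorphism by \eqref{cK3}, and it respects the filtrations. Write $X=X(V,\theta)$, with filtration $F_\bullet$, and put $\sS(u)=\rho K(u)+\sigma(u)$, where $\sigma(u)=\sum_{r\ge1}\sigma^{(r)}u^{-r}$. By \eqref{KRE}, relation \eqref{RE} takes the form
\begin{equation}\label{sig}
R\,\big(\sigma_1Q\sigma_2+\sigma_1QK_2+K_1Q\sigma_2\big)=\big(\sigma_2Q\sigma_1+K_2Q\sigma_1+\sigma_2QK_1\big)\,R,
\end{equation}
with the same arguments as in \eqref{RE}. Let $\tilde\sigma^{(r)}$ be the class of $\sigma^{(r)}$ in $\End V\ot\gr_{r-1}X$. The entries of these matrices generate $\gr X$.

Consider the component of \eqref{sig} of degree $-n$ in $(u,v)$. Its terms lie in $F_{n-2}$, except for those containing $\sigma^{(n)}$, which cancel. Reducing modulo $F_{n-3}$ and summing over $n$, we get
\begin{equation}\label{lie}
[\tilde\sigma_1(u),\tilde\sigma_2(v)]+\frac{[\Omega,\tilde\sigma_1(u)+\tilde\sigma_2(v)]}{u-v}+\frac{[\tilde\sigma_1(u)-\tilde\sigma_2(v),\Omega^\theta]}{u+v}=0 .
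\end{equation}
So the entries of the $\tilde\sigma^{(r)}$ span a Lie subalgebra $\mathfrak l$ of $\gr X$. Taking residues at $u=\pm v$ gives
\begin{equation}\label{res}
[\Omega,\tilde\sigma^{(r)}_1+\tilde\sigma^{(r)}_2]=0,\qquad[\tilde\sigma_1^{(r)}-(-1)^r\tilde\sigma_2^{(r)},\Omega^\theta]=0 .
\end{equation}

Next take the component of \eqref{sig} of degree $-r-2$, and extract the coefficient of $(u-v)^{-2}$ in its Laurent expansion at $u=v$. Only terms containing some $R^{(i)}$ with $i\ge2$ contribute. Those quadratic in $\sigma$ lie in $F_{r-2}$. So do those linear in $\sigma$, unless they are a product of $R^{(2)}$ and $\sigma^{(r)}$. Therefore
\begin{equation}\label{dbl}
[R^{(2)},\tilde\sigma_1^{(r)}+\tilde\sigma_2^{(r)}]=0 .
\end{equation}

Apply a linear functional on $\gr_{r-1}X$ to $\tilde\sigma^{(r)}$. By \eqref{res}, \eqref{dbl} and Lemma \ref{L:lin}(ii), the result is $\rho(y)$ plus a scalar, for some $y\in\g$. Since $[1\ot y,\Omega^\theta]=-[\theta y\ot1,\Omega^\theta]$, the second equation in \eqref{res} forces $\theta y=(-1)^{r-1}y$. Let $\{e_i\}$ be an orthonormal basis of $\h$ if $r$ is odd, and of $\m$ if $r$ is even. We have shown that
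\[
\tilde\sigma^{(r)}=\sum_i\rho(e_i)\ot\sigma_{i,r}+1\ot\gamma_r
\]
for some $\sigma_{i,r},\gamma_r\in\mathfrak l$. These elements span $\mathfrak l$. Hence the ordered monomials in them span $\gr X$.

By Theorem \ref{T:tensor}, the associated graded algebra of the target of $\Phi$ is $U(\cH)\ot\CC[f_1,f_2,\dots]$. By \eqref{cl}, the map $\gr\Phi$ sends $\sigma_{i,r}$ to $2e_it^{r-1}$ and $\gamma_r$ to $f_r$. So it sends the ordered monomials to a PBW basis. Thus $\gr\Phi$ is bijective, and so is $\Phi$.

The automorphisms in (i) fix $Y^{\rm tw}$ and send $f(u)$ to $g(u)f(u)$, which proves (i). For (ii), equations \eqref{cK1} and \eqref{cK2} and the invariance of $\xi$ show that $\Phi$ maps the left side of \eqref{norm} to $f(u+a)f(u)\,\xi$. The coefficients of $f(u+a)f(u)-1$ generate the ideal $(f_1,f_2,\dots)$, which proves (ii). \qed

\subsection{A proof of Theorem \ref{T:class}}\label{S:66}

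Let $k$ be a solution. As in \cite{Gom}, the component of \eqref{genRE} of degree $-1$ gives
\[
(\rho'\ot\rho')\Omega=(\rho\ot\rho)\Omega,\qquad(\rho\ot\rho')\Omega=(\rho'\ot\rho)\Omega .
\]
The first equation shows that $\rho'=\rho\theta$ on $\g$, for an automorphism $\theta$. The second shows that $\theta$ is self-adjoint. As $\theta$ is also orthogonal, $\theta^2=\id$.

Put $\rho''=\rho'\psi$. It agrees with $\rho$ on $\g$, and $R_{21}^{\rho'\rho'}=R^{\rho''\rho''}$. The double pole at $u=v$ in the component of degree $-2$ gives $(\rho''\ot\rho'')R^{(2)}=(\rho\ot\rho)R^{(2)}$. By \eqref{R3} and Lemma \ref{L:lin}(i), there is $a\in\CC$ with $\rho''(J(x))-\rho(J(x))=a\rho(x)$. That is, $\rho'=\rho\tau_a\psi$.

Conversely, for such $\rho'$ we have
\[
R^{\rho'\rho'}_{21}=R^{\rho\rho},\qquad R^{\rho\rho'}(z)=R_{21}^{\rho\rho'}(z)=(\rho\ot\rho)Q(z+a).
\]
So \eqref{genRE} says that $\sS(u)\mapsto k(u-a/2)$ is a character of $X(V,\theta)$. By Theorem \ref{T:pres}, these characters are the pairs $(\chi,g)$ in the statement.

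It remains to find the characters of $Y^{\rm tw}$; the answer is also in \cite{BR,Lu26}. A character vanishes on $[\h,\h]$, and on $B(\m)=[\h,B(\m)]$ or $G(\g)=[\g,G(\g)]$. If $\h$ is semisimple, the counit is therefore the only character.

Otherwise $\h/[\h,\h]$ is one-dimensional, and the abelianization of $Y^{\rm tw}$ is a quotient of a polynomial ring in one variable. It is enough to exhibit infinitely many characters. In this case $\h$ is the Levi subalgebra at a node $i$ with coefficient $1$ in the highest root, and $\m=\m^+\oplus\m^-$ with $\m^\pm$ irreducible. For each $l\ge1$, the irreducible $\g$-module of highest weight $l\varpi_i$ extends to $Y$ with $J(x)=0$ \cite[Theorem~7]{Dri85}. Shifting, it extends with $J(x)=cx$ for any $c\in\CC$.

The highest vector $v$ spans an $\h$-submodule, and $B(\m^+)v=0$ for weight reasons. The element $C_\h$ acts by scalars on $\CC v$ and on the irreducible $\h$-module $\m^-v$. So $B(\m^-)v=0$ for a suitable $c$. Then $\CC v$ is a $Y^{\rm tw}$-module, and different $l$ give different characters. \qed

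\subsection{A proof of Theorem \ref{T:mero}}\label{S:67}

{\it The $R$-matrix.} We use the following facts from \cite{GTW} and \cite[Section 5]{GT}. On a tensor product of two $Y$-modules, $R=R^+R^0R^-$, where $R^\pm$ are rational and equal to $1$ at infinity. The factor $R^0$ is the unique formal solution with constant term $1$ of $R^0(z+\ell)=A(z)R^0(z)$. Here $\ell>0$, and $A(z)=1+O(z^{-2})$ is rational with commuting values.

The Borel transform of $\log R^0$ is thus $\widehat{\log A}(\zeta)/(e^{-\ell\zeta}-1)$. The numerator is entire of exponential type and vanishes at $0$. So $R$ is summable, and the difference equation continues $R^\uparrow$ meromorphically to $\CC$. The same holds for $Q$, which is $R$ on a twisted module.

{\it A difference equation.} Write $\varphi^-(z)=\varphi(z-\kappa)$, where now $\kappa=c_\g/4>0$.

\begin{Lemma}\label{L:borel}
Let $T$ be a linear involution of a finite-dimensional space $E$. Suppose that $y\in z^{-1}E[[z^{-1}]]$ satisfies
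\[
y+Ty^-=g_0+g_1(y,y^-)+g_2(y,y^-),
\]
where $g_i\colon E\oplus E\to E$ is a homogeneous polynomial map of degree $i$ whose coefficients are summable series, and $g_1=O(z^{-1})$. Then $y$ is summable.
\end{Lemma}

\begin{proof}
Subtract from $y$ its terms up to order $z^{-N}$. The remainder satisfies an equation of the same form, and the norm $c$ of the coefficient of $z^{-1}$ in the new $g_1$ does not depend on $N\ge1$. So we may assume that $y=O(z^{-N-1})$, with $N$ as large as we wish and $c$ fixed.

The operator $\cD\varphi=\varphi+T\varphi^-$ multiplies Borel transforms by $1+Te^{\kappa\zeta}$. On a thin half-strip $D$, both $(1+Te^{\kappa\zeta})^{-1}$ and $e^{\kappa\zeta}(1+Te^{\kappa\zeta})^{-1}$ have norm at most $C_0(1+|\zeta|^{-1})$. Fix $N>C_0c$. Put $\Gamma(\varphi)=g_1(\varphi,\varphi^-)+g_2(\varphi,\varphi^-)$. Since $\Gamma(y)=O(z^{-N-2})$, we can write
\begin{equation}\label{fix}
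y=y_0+\cD^{-1}\Gamma(y),\qquad y_0=O(z^{-N-1}),\qquad\cD y_0=g_0 .
\end{equation}
The last equation and the bounds above show that $y_0$ and $y_0^-$ are summable.

Let $W$ be a scalar series with non-negative coefficients, convergent at infinity. Write $\varphi\prec W$ if the constant term of $W$ bounds that of $\varphi$, and $\hat\varphi$ is holomorphic on $D$ with $|\hat\varphi(\zeta)|\le\hat W(|\zeta|)$. Then $\varphi$ is summable. Products of series correspond to convolutions along segments, and $D$ is convex. So $\prec$ is compatible with sums and products. Dividing a Borel transform by $\zeta$ sends $z^{-n-1}$ to $z^{-n}/n$. Hence, if $\varphi\prec W=O(z^{-N-2})$, then
\begin{equation}\label{maj}
\cD^{-1}\varphi\prec C_0(1+z/N)W,\qquad(\cD^{-1}\varphi)^-\prec C_0(1+z/N)W .
\end{equation}

Shrinking $D$ if necessary, choose convergent majorants
\[
y_0,\,y_0^-\prec W_0=O(z^{-N-1}),\qquad g_1\prec m_1=cz^{-1}+O(z^{-2}),\qquad g_2\prec m_2,
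\]
where $g_1$ and $g_2$ are normed as symmetric multilinear maps for the maximum norm on $E\oplus E$. Define
\[
y_{j+1}=y_0+\cD^{-1}\Gamma(y_j),\qquad W_{j+1}=W_0+C_0(1+z/N)(m_1W_j+m_2W_j^2).
\]
By \eqref{maj} and induction, $y_{j+1}-y_j$ and its shift are majorized by $W_{j+1}-W_j$.

Since $C_0c/N<1$, the implicit function theorem, applied to the unknown $zW$, gives a convergent solution $W=O(z^{-N-1})$ of
\[
W=W_0+C_0(1+z/N)(m_1W+m_2W^2).
\]
Its coefficients are non-negative, because $1-C_0c/N$ times each of them is a polynomial with non-negative coefficients in the earlier ones. By induction $W_j\le W$ coefficientwise. So the $\hat y_j$ converge locally uniformly on $D$. The limit is the Borel transform of a solution $y'\prec W$ of \eqref{fix}, and $y'$ is summable.

Suppose that $y-y'$ has leading term $ez^{-n-1}$, where $n\ge N$. Comparing leading terms in \eqref{fix} gives $|e|\le C_0c|e|/N$, so $e=0$. Hence $y=y'$.
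\end{proof}

{\it The $K$-matrix.} Let $b\in Y^{\rm tw}$ act on $M^*$ by the transpose of $\beta(b)$, and put $M'=M\oplus M^*$. The adjoint of $b$ for the natural symmetric form on $M'$ is $\beta(b)$. Let $T$ be the involution of $\End V\ot\End M'$ that takes adjoints in the second factor. For $F=\cK_{V,M'}$, equation \eqref{cross} reads
\begin{equation}\label{Feq}
\Lambda_z\big(TF(z-\kappa)\big)\,F(z)=1,\qquad\Lambda_z(A)=\sum\big(\rho S(q')\ot1\big)\,A\,\big(\rho(q'')\ot1\big).
\end{equation}
The entries of $\Lambda_z=\id+O(z^{-1})$ are linear combinations of the entries of $Q(2z)$ on $V^*\ot V$. They are therefore summable, with meromorphic sums. Substituting $F=1+y$ in \eqref{Feq} gives an equation of the form treated in Lemma \ref{L:borel}. So $F$ is summable, and so is its block $\cK_{V,M}$.

In a right half-plane the Borel sum satisfies
\[
F^\uparrow(z-\kappa)=T\,(\Lambda_z^\uparrow)^{-1}\big(F^\uparrow(z)^{-1}\big).
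\]
Both inverses exist generically, since $\Lambda^\uparrow_z$ and $F^\uparrow(z)$ tend to the identity as $z\to+\infty$. This formula continues $F^\uparrow$ meromorphically to $\CC$, in steps of length $\kappa$.

Naturality and the one-variable identities \eqref{cK1} and \eqref{cK2} pass to Borel sums, and then to $\CC$ by continuation. In the same way, for $Y$-modules $V$ and $V'$ and generic $a$, the flip composed with $R^\uparrow(a)$ is a module map $V(a)\ot V'\to V'\ot V(a)$. Naturality for this map, together with the shift property and the first identity in \eqref{cK2}, gives \eqref{cK3} with $u=z+a$ and $v=z$. \qed

\end{document}
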